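# The high temperature limit of pinned elastic manifolds is a universal ground state problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that elastic manifolds of internal dimension two and three, with any number of components and short ranged disorder, have a universal scaling limit at high temperature. The limit is a zero temperature problem in a potential with a Gaussian correlator. We construct it by subtracting one explicit constant from the energy. The free energy and the thermally averaged shape converge in law, and the free energy variance and the roughness converge to nontrivial scaling functions. The disorder enters only through its integrated variance. The energy scale is much larger than the temperature, and in dimension two the length scales carry logarithms.

---

Domain walls and vortex lattices in impure materials are commonly described by an $N$-component displacement field on a $d$-dimensional internal space, subject to a random potential [1]. Pinning dominates beyond the Larkin length [2]. Heating increases this length, because thermal motion averages the potential [1,3]. Bustingorry, Le Doussal and Rosso [4] proposed that at high temperature the whole crossover becomes universal, with the elasticity $\kappa$ and the disorder strength $g$ as its only parameters. They tested this numerically for $d=N=1$. For other dimensions they gave dimensional and functional renormalization group (FRG) arguments.

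For $d=1$ the proposal is now well understood. Alberts, Khanin and Quastel proved convergence to the $\delta$-correlated polymer for $N=1$ [5]. Later work weakened the hypotheses [6], reached longer polymers [7] and treated the marginal case $N=2$ [8]. For $d\ge2$, Dembin, Elboim, Hadas and Peled obtained bounds on ground state exponents and relations between them [9], and the free energy is known as $N\to\infty$ [10]. To our knowledge, no high temperature scaling limit has been established for $d\ge2$ at finite $N$. The disorder expansion behind [5,6] does not apply there, since the fluctuations of $\ln Z$ diverge at the Larkin length.

This Letter proves universality for $d=2,3$ and every $N$, and identifies the limit. We lower the ultraviolet cutoff with Polchinski's exact flow [11]. Up to small terms, the law of the free energy then changes through a single three-replica quantity, which we bound nonperturbatively. The other tools we borrow are the statistical tilt symmetry (STS) [12], the localization argument of [9], Stein's method [13] and Lindeberg replacement [7,14].

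The model has $x\in(\mathbb Z/L\mathbb Z)^d$, $u(x)\in\mathbb R^N$ and energy

$$
H=\frac\kappa2\sum_x\Big[|\nabla(u-w)|^2+\frac{\mu^2}{L^2}|u-w|^2\Big]+\sum_xV(u(x),x).\tag{1}
$$

Here $\mu>0$ is fixed and $w(x)$ is a reference shape, equal to zero unless stated. The free energy is $F(w)=-T\ln Z$. We write $\mathbb E$ for disorder averages and $\langle\cdot\rangle$ for thermal averages.

The fields $V(\cdot,x)$ are independent copies of a centered, stationary, measurable field with $g=\int d^Nu\,\mathbb EV(u)V(0)>0$. This field may be Gaussian with integrable covariance. It may instead have a finite range of dependence and satisfy $\mathbb Ee^{c|V(0)|}<\infty$ for some $c>0$, which includes Poissonian pins.

Let $G_L$ be the diagonal entry of $(-\nabla^2+\mu^2/L^2)^{-1}$. It tends to a positive constant for $d=3$ and equals $(\ln L)/2\pi+O(1)$ for $d=2$. The scales of displacement, length and energy are

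$$
a^2=\frac{G_LT}{\kappa},\qquad b=\Big(\frac{\kappa^2a^{4+N}}{g}\Big)^{\frac1{4-d}},\qquad E_0=\kappa a^2L^{d-2}.\tag{2}
$$

Rescale $x$ to the unit torus, with mesh $\epsilon=1/L$. Put $\int_x=\epsilon^d\sum_x$, $(h,h')=\int_xh\cdot h'$ and $D=-\nabla^2+\mu^2$. We keep these notations in the continuum. An operator with symbol $C_p$ has kernel $C(x)=\sum_pC_pe^{ip\cdot x}$. With $w=a\psi$ and $u=a(\psi+\phi)$, the elastic energy is $\frac12E_0(\phi,D\phi)$. The effective temperature is $\tau=T/E_0=1/D^{-1}(0)$. It vanishes like $1/L$ for $d=3$ and like $1/\ln L$ for $d=2$.

We therefore introduce a continuum ground state problem. Let $R(u)$ be a covariance function with bounded derivatives of all orders. Let $W$ be the centered Gaussian process with $\mathbb EW(\phi)W(\phi')=\int_xR(\phi-\phi')$. Fix a smooth nonincreasing function $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set

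$$
C_K=\frac{\vartheta(D/K^2)}{D},\qquad U_K(\psi)=\min_{\phi\in\operatorname{ran}C_K}\Big[\tfrac12(\phi,C_K^{-1}\phi)+W(\psi+\phi)\Big].\tag{3}
$$

Let $\phi_K$ be a minimizer for $\psi=0$. In the two statements below, $\psi$ ranges over trigonometric polynomials and convergence refers to all finite dimensional distributions.

**Result A.** *Let $d=2$ or $3$. As $K\to\infty$, the energies $U_K(\psi)-\frac12\Delta_uR(0)\,C_K(0)$ and the Fourier coefficients of $\phi_K$ converge jointly in law.*

Write $U_\infty$ for the limiting energy minus its mean, $\phi_\infty$ for the limiting shape, and $S_p=\mathbb E|\phi_{\infty,p}|^2$.

**Result B.** *Let $d=2$ or $3$, and let $T,L\to\infty$ with $L/b\to\ell\in(0,\infty)$. Then $[F(a\psi)-\mathbb EF]/E_0$ and the Fourier coefficients of $\langle u\rangle/a$ converge jointly in law to $U_\infty(\psi)$ and those of $\phi_\infty$, for the correlator*

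$$
R_*(u)=\ell^{4-d}(4\pi)^{-N/2}e^{-u^2/4}.\tag{4}
$$

*Let $B(x)=\mathbb E\langle|u(x)-u(0)|^2\rangle$, and let $B_0(x)$ be its value without disorder. Then, uniformly in the rescaled position $x$,*

$$
\frac{\operatorname{Var}F}{E_0^2}\to\operatorname{Var}U_\infty(0),\qquad \frac{B(x)-B_0(x)}{a^2}\to2\sum_p(1-\cos p\cdot x)\,S_p.\tag{5}
$$

*Moreover $0<\operatorname{Var}U_\infty(0)<\infty$, every $S_p$ is positive, and $\sum_pS_p<\infty$.*

The proofs pass through lattice models with free energy

$$
U(\psi)=-\tau\ln\big\langle e^{-W(\psi+\phi)/\tau}\big\rangle_0,\qquad W(\phi)=\sum_xW_x(\phi(x)).\tag{6}
$$

Here $\langle\cdot\rangle_0$ is the Gaussian average with covariance $\tau C$, and $\tau\lesssim1$. The symbol obeys $0\le C\le D^{-1}$ and is supported in $|p|\lesssim K\lesssim1/\epsilon$, with $K$ large. Thus $C(0)\lesssim K$ for $d=3$ and $C(0)\lesssim\ln K$ for $d=2$.

The $W_x$ are independent, centered and stationary. Write $\|X\|_{(n)}=(\mathbb E\langle|X|^n\rangle)^{1/n}$, and $\|\cdot\|_n$ for spatial norms. We call the disorder *regular* if, for each fixed $j,n$ and small $\epsilon$,

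$$
\|\partial_u^jW_x(u)\|_{(n)}\lesssim\omega:=\epsilon^{d/2},\qquad \mathbb Ee^{n|W_x(u)|/\tau}\lesssim1.\tag{7}
$$

"Gaussian disorder" will mean that $W_x$ is Gaussian with covariance $\epsilon^dR$, where $R$ has bounded derivatives. It is regular when $\omega\lesssim\tau$, which always holds below. Implicit constants do not depend on $\epsilon$, $K$, $\tau$ or the shapes $\psi$.

For finitely many shapes $\psi_\alpha$, consider the vector $U_\alpha=U(\psi_\alpha)$. We compare two models by

$$
\operatorname{dist}(U,U')=\sup_f|\mathbb Ef(U-\mathbb EU)-\mathbb Ef(U'-\mathbb EU')|,
$$

where the derivatives of $f$ of orders one to five are bounded by one. To bound this distance it suffices to compare $U+c$ with $U'$ for some deterministic $c$. Indeed, linear $f$ then control the difference of the means.

We begin with the consequences of stationarity and independence. Shifting the Gaussian measure gives, at $\psi=0$,

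$$
\tau\ln\langle e^{(j,\phi)/\tau}\rangle=\tfrac12(j,Cj)+U(0)-U(Cj).\tag{8}
$$

The process $U(\psi)$ is stationary, and the law of the Gibbs measure of $\phi$ does not depend on $\psi$. Put $\delta\phi=\phi-\langle\phi\rangle$. The second difference of (8) in the direction $j$ is an integral of thermal variances. Averaging it gives the STS identity

$$
\mathbb E\langle(j,\delta\phi)^2\rangle=\tau(j,Cj).\tag{9}
$$

Neither formula requires smooth disorder.

If $W_x$ is removed from the energy, it is independent of $\phi$. Let $\langle\cdot\rangle_c$ be the resulting cavity average. Restoring $W_x$ with strength $s\in[0,1]$ multiplies the Gibbs density by at most $\exp[(|W_x|+\langle|W_x|\rangle_c)/\tau]$. This factor has bounded moments. Hence the bounds $\lesssim\omega$ in (7) also hold at $u=\phi(x)$. The same is true when two sites are varied.

In particular, removing one site changes $U$ by $O(\omega)$ in every moment. For martingale differences and $n\ge2$, Burkholder's inequality gives $\|\sum X_i\|_{(n)}^2\lesssim\sum\|X_i\|_{(n)}^2$ [15]. For $h$ supported in a set $\Lambda$ of volume $|\Lambda|$, we obtain

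$$
\|U-\mathbb EU\|_{(n)}\lesssim1,\qquad\|U(\psi+h)-U(\psi)\|_{(n)}\lesssim|\Lambda|^{1/2}.\tag{10}
$$

The second bound uses that both terms have the same mean given the disorder outside $\Lambda$.

Next let $M=\sum_xM_x(\phi(x))$. Suppose that $M_x(u)$ is centered, depends only on $W_x$, and has moments $\lesssim\omega z(x)$. Then

$$
|\mathbb E\langle M\rangle|\lesssim\|z\|_1/\tau,\qquad\|M\|_{(2)}\lesssim\|z\|_2+\|z\|_1/\tau.\tag{11}
$$

To see this, give strengths $s,t$ to two sites $x\ne y$. The quantity $\mathbb E\langle M_x\rangle$ vanishes at $s=0$ and has derivative $O(\omega^2z(x)/\tau)$. The quantity $\mathbb E\langle M_xM_y\rangle$ vanishes when $st=0$ and has mixed derivative $O(\omega^4z(x)z(y)/\tau^2)$. Summing these bounds and the diagonal terms proves (11).

We now show that, for $d=3$, local thermal fluctuations are nearly Gaussian, although the energy $\mathcal H=\frac12(\phi,C^{-1}\phi)+W$ is not convex. The input is a bound on the averaged Hessian:

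$$
\mathbb E\langle\partial_h^2W\rangle\le m^2\|h\|_2^2,\qquad m^2=c_1K.\tag{12}
$$

For regular disorder with $\tau\asymp1/K$, this follows from (11). For Gaussian disorder it holds at any $\tau$. Integration by parts, with superscripts denoting replicas, gives

$$
\mathbb E\langle W_x''\rangle=\epsilon^d\tau^{-1}\,\mathbb E\big\langle R''(\phi^1(x)-\phi^2(x))-R''(0)\big\rangle.
$$

This is $O(\epsilon^dC(0))$ by (9), because $R$ is even.

Set $A=C/(1+m^2C)$. For $X=(j,\delta\phi)$, let $\partial$ be the derivative along $Aj$, and decompose $X=\eta+\rho$ with $\eta=\partial\mathcal H$. Thermal integration by parts reads $\langle\eta\Phi\rangle=\tau\langle\partial\Phi\rangle$. It gives $\langle\rho\rangle=0$ and $\langle X\eta\rangle=\tau(j,Aj)$. Together with (12), it also gives $\mathbb E\langle\eta^2\rangle\le\tau(j,Aj)$. Combining these with (9),

$$
\mathbb E\langle\rho^2\rangle\le\tau\,(j,(C-A)j).\tag{13}
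$$

At large momenta $C-A\le m^2C^2$ is much smaller than $C$.

Suppose $\tau\lesssim1/K$. Let $X=(X_i)$ consist of a bounded number of point values of $\delta\phi$, possibly in different replicas. We claim that for smooth $\Phi$ there is a deterministic $c_\Phi$ with

$$
\mathbb E\,|\langle\Phi(X)\rangle-c_\Phi|\lesssim K^{-1/2}\|\Phi''\|_\infty.\tag{14}
$$

Let $Z$ be an independent centered Gaussian vector with the deterministic covariance $\tau\partial_iX_k$. Include it in the brackets, let $c_\Phi=\langle\Phi(Z)\rangle$, and put $X_\theta=X\sin\theta+Z\cos\theta$. Integrating $\eta$ and $Z$ by parts, with repeated indices summed,

$$
\frac d{d\theta}\langle\Phi(X_\theta)\rangle=\cos\theta\,\langle\rho_i\Phi_i(X_\theta)\rangle,\qquad
\frac d{d\theta}\langle\rho_i\Phi_i(X_\theta)\rangle=\cos\theta\,\langle(\rho_i\rho_k+\tau\partial_k\rho_i)\Phi_{ik}(X_\theta)\rangle.
$$

The quantity $\langle\rho_i\Phi_i\rangle$ vanishes at $\theta=0$, so it remains to bound the two terms in the last bracket.

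By (13), $\mathbb E\langle\rho_i^2\rangle\le\tau\sum_pm^2/[D_p(D_p+m^2)]\lesssim\tau m$. Within one replica,

$$
\partial_k\rho_i=m^2(Aj_i,Aj_k)-\partial_i\partial_kW,
$$

and between replicas this derivative is zero. The kernel of $A$ obeys $\|A\|_2^2\lesssim1/m$ by Parseval and $\|A\|_4^2\lesssim K^{1/2}$ by Hausdorff–Young. So (11) gives $\tau\mathbb E\langle|\partial_k\rho_i|\rangle\lesssim\tau K^{1/2}+1/m$. Both contributions are $O(K^{-1/2})$, which proves (14).

Next we vary the temperature at fixed $C$ and fixed Gaussian disorder, for $d=2$ or $3$. Let $n_C$ be the dimension of the range of $C$, and $I$ the relative entropy of the Gibbs measure with respect to $\langle\cdot\rangle_0$. Differentiating (6),

$$
\partial_\tau U=I-\frac{\langle(\phi,C^{-1}\phi)\rangle}{2\tau}+\frac{n_C}2.
$$

The entropy inequality for linear observables gives $2\tau I\ge(\langle\phi\rangle,C^{-1}\langle\phi\rangle)$. With (9), this shows $\mathbb E\partial_\tau U\ge0$.

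The Gaussian logarithmic Sobolev inequality [16] states that $2\tau I\le\langle(\nabla_\phi W,C\nabla_\phi W)\rangle$. Substitute $\nabla_\phi W=\nabla_\phi\mathcal H-C^{-1}\phi$ and integrate by parts. With $\Delta_uW=\sum_x\Delta_uW_x$, this yields

$$
\partial_\tau U\le\tfrac12C(0)\langle\Delta_uW\rangle\le\tfrac12C(0)\big(U[W]-U[W-\Delta_uW]\big).\tag{15}
$$

The last step is the concavity of $U$ in the potential.

Both free energies in (15) have Gaussian disorder, so their variances are bounded by (10). Their means are $O(C(0))$, because

$$
\partial_s\mathbb EU[sW]=-s\tau^{-1}\,\mathbb E\Big\langle\int_x\big[R(0)-R(\phi^1-\phi^2)\big]\Big\rangle
$$

and (9) applies. A variable with nonnegative mean satisfies $\mathbb E|X|\le2\mathbb EX_+$. Hence

$$
\mathbb E|\partial_\tau U|\lesssim C(0)\,[1+C(0)].\tag{16}
$$

We turn to the flow of the cutoff, at fixed $\tau$ and for Gaussian disorder. Let $C$ depend on a parameter $s$, with $C(0)$ decreasing. At the same time, smooth the potential by $\dot W=-\frac\tau2\dot C(0)\Delta_uW$. Let $\Gamma_v$ be the Gaussian density of variance $v$ per component. A decrease $t$ of $\tau C(0)$ then turns $R$ into $\Gamma_{2t}*R$.

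In the derivative of (6) the Laplacian terms cancel, leaving

$$
\dot U=-\tfrac12\langle Q\rangle,\qquad Q=\sum_{x,y}\dot C(x-y)\,W'_x\cdot W'_y.
$$

At a fixed configuration, $Q$ has mean $\bar Q=-\Delta_uR(0)\dot C(0)$.

We integrate both factors $W'$ by parts. In this computation configurations include their offset $\psi_\alpha$, and $\langle\cdot\rangle_\alpha$ is the corresponding Gibbs average. At fixed $\phi$, each integration perturbs $W(\phi')$ in the direction $r(x)=R'(\phi(x)-\phi'(x))$. This vanishes at $\phi'=\phi$.

Write $[r,r']=(r,\dot Cr')$. Averaging over $\phi'$, put $r_\beta=\langle r\rangle_\beta$ and $v_\beta=\langle[r-r_\beta,r-r_\beta]\rangle_\beta$. The first variation of $U_\beta$ is $r_\beta$, and its contracted second variation is $-v_\beta/\tau$. The Gibbs density is $e^{(U_\alpha-W(\phi))/\tau}$. With subscripts on $f$ denoting derivatives, we find

$$
\mathbb Ef_\alpha\langle Q-\bar Q\rangle_\alpha=\mathbb E\Big\langle\sum_{\beta\gamma}f_{\alpha\beta\gamma}[r_\beta,r_\gamma]+\sum_\beta f_{\alpha\beta}\frac{2[r_\alpha,r_\beta]-v_\beta}{\tau}+f_\alpha\frac{[r_\alpha,r_\alpha]-v_\alpha}{\tau^2}\Big\rangle_\alpha.\tag{17}
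$$

The first term is $O(\|\dot C\|_{\rm op})$. In the second, $\langle r_\alpha\rangle_\alpha=0$ because $R'$ is odd. Both parts of that term are therefore thermal covariances of Lipschitz functions of the local displacement. By (9), the term is $O(\|\dot C\|_{\rm op}C(0))$.

For the third term, define

$$
J(x)=R'(\phi^1-\phi^2)+R'(\phi^2-\phi^3)+R'(\phi^3-\phi^1).
$$

Expanding the square shows that $\langle[r_\alpha,r_\alpha]-v_\alpha\rangle_\alpha=-\frac13\langle[J,J]\rangle_\alpha$. Thus

$$
\frac d{ds}\mathbb Ef(U)=\sum_\alpha\mathbb E\,f_\alpha\Big(\tfrac12\Delta_uR(0)\dot C(0)+\frac{\langle(J,\dot CJ)\rangle_\alpha}{6\tau^2}\Big)+O\big(\|\dot C\|_{\rm op}[1+C(0)]\big).\tag{18}
$$

Any deterministic part of the large parenthesis only shifts $U$ by a constant. Note also that $J$ is unchanged when $\phi$ is replaced by $\delta\phi$, and that the linear part of $R'$ cancels in it.

The central estimate concerns $C=C_K$ and $s=-\ln K$. Put $\nu=1/2$ for $d=2$ and $\nu=25/12$ for $d=3$. Assume $\tau\ge K^{-\nu}$, and for $d=3$ also $\tau\lesssim1/K$. We claim that

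$$
\mathbb E\,\big|\tau^{-2}\langle(J,\dot CJ)\rangle-c\big|\lesssim K^{-1/12},\tag{19}
$$

where $c$ is deterministic, and $c=0$ when $\tau=K^{-\nu}$.

The symbol $\dot C=2K^{-2}\vartheta'(D/K^2)$ is smooth on the scale $K$. By summation by parts, its kernel has $L^1$ norm $O(K^{-2})$. For $d=2$, the boundedness of $J$ already proves (19). For $d=3$ and $\tau\ge K^{-6/5}$, apply (14) to $J(x)\cdot J(y)$. The error is $O(\tau^{-2}K^{-5/2})=O(K^{-1/10})$.

There remains the range $K^{-25/12}\le\tau\le K^{-6/5}$ for $d=3$. It requires a regularity bound, which we obtain by adapting [9]. For dyadic $k\le2K$, let $P_k=\vartheta(D/k^2)-\vartheta(4D/k^2)$, with $P_1=\vartheta(D)$. For any $n$ and any $\delta>0$,

$$
\|P_k\phi(x)\|_{(n)}+k^{-1}\|\nabla P_k\phi(x)\|_{(n)}\lesssim K^\delta\big(k^{-1/4}+\sqrt{\tau k}\,\big).\tag{20}
$$

To prove it, write a component of either quantity as $(j,\phi)$ and let $h=Cj$. Then $(j,Cj)\le c_2k$. Taking $t=y/(c_2k)$ in (8) gives

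$$
\langle\mathbf 1_{(j,\phi)>y}\rangle\le\exp\Big[\frac1\tau\Big(|U(th)-U(0)|-\frac{y^2}{2c_2k}\Big)\Big].\tag{21}
$$

Choose $y$ equal to the right side of (20), and let $\Lambda$ be the ball of radius $K^\delta/k$ around $x$. By summation by parts, $h$ is smaller than any power of $1/K$ outside $\Lambda$. Jensen's inequality and (11) then show that $U(th\mathbf 1_{\Lambda^c})-U(0)$ is equally small in mean square.

By (10), the rest of the increment has moments $\lesssim K^{3\delta/2}k^{-3/2}$. On the other hand, $y^2/k\ge K^{2\delta}(k^{-3/2}+\tau)$. So the disorder average of the probability in (21) is smaller than any power of $1/K$. Using (21) for all $y$, with $\Lambda$ the whole torus, also gives $\|(j,\phi)\|_{(n)}\lesssim\sqrt k$. These two facts, applied to $\pm j$, prove (20). The argument covers any dyadic $k\lesssim K$, and hence every piece of $\phi$.

Summing over $k$ gives

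$$
\|\nabla\delta\phi(x)\|_{(n)}^2\lesssim K^{2\delta}(K^{3/2}+\tau K^3).\tag{22}
$$

Set $\lambda=K^{-1/24}$. The part of $\delta\phi(x)$ with $k>K^{1/5}$ has moments $\lesssim K^{\delta-1/20}$. It therefore exceeds $\lambda/2$ with probability smaller than any power of $1/K$. The remaining part has variance $\lesssim\tau K^{1/5}$ by (9). Chebyshev's inequality gives

$$
\mathbb E\langle\mathbf 1_{|\delta\phi(x)|>\lambda}\rangle\lesssim\tau K^{17/60}.\tag{23}
$$

Since $\dot C$ is supported where $D\ge K^2$, we have $|(J,\dot CJ)|\lesssim K^{-4}\int_x|\nabla J|^2$. Also $|R''(u)-R''(0)|\lesssim\min(1,u^2)$. On each edge, $|\nabla J|^2$ is thus bounded by a constant times a finite sum of terms

$$
X^2\big(\lambda^2v^2+\mathbf 1_{|Y|>\lambda}\big),\qquad v=\min(|Y|,\lambda).
$$

Here $X$ is a component of $\nabla\delta\phi$ on the edge, and $Y$ is a component of $\delta\phi$ at an endpoint, each in one of the replicas. By (22), (23) and Hölder's inequality with large $n$, the indicator contributes $\lesssim(K^{3/2}+\tau K^3)\tau K^{1/3}$.

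For the other term, insert $X=\eta+\rho$ and integrate by parts:

$$
\langle X^2v^2\rangle=\tau\,\partial X\,\langle v^2\rangle+2\tau\,\partial Y\,\langle Xvv'\rangle+\langle\rho Xv^2\rangle.
$$

The constants satisfy $|\partial X|\lesssim K^3$ and $|\partial Y|\lesssim K^2$. Cauchy–Schwarz then gives

$$
\langle X^2v^2\rangle\lesssim\tau K^3\langle Y^2\rangle+\tau^2K^4+\lambda^2\langle\rho^2\rangle.
$$

By (9), $\mathbb E\langle Y^2\rangle\lesssim\tau K$. By (13), $\mathbb E\langle\rho^2\rangle\lesssim\tau m^2\sum_pp^2C_p^2\lesssim\tau K^2$. Collecting the terms,

$$
\tau^{-2}\,\mathbb E\langle|(J,\dot CJ)|\rangle\lesssim K^{-1/12}+\tau^{-1}K^{-13/6}+K^{-2/3}\lesssim K^{-1/12}.
$$

This completes the proof of (19).

We can now construct the continuum model. Start from Gaussian disorder with correlator $R$, cutoff $K'$ and temperature $K'^{-\nu}$. Lower the cutoff to $K$ while raising the temperature along the curve $\tau=K^{-\nu}$. Per unit of $\ln K$, the change of cutoff costs $O(K^{-1/12})$ in distance, by (18) and (19). The change of temperature costs the same order, by (16). Denoting a model by its cutoff, temperature and correlator, we get

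$$
\operatorname{dist}\big[(K',K'^{-\nu},R),\,(K,K^{-\nu},\Gamma_{2t}*R)\big]\lesssim K^{-1/12},\qquad t=\int_K^{K'}k^{-\nu}\,dC_k(0)\lesssim K^{d-2-\nu}.\tag{24}
$$

At fixed $K$ and $\tau>0$, the law of $U$ is continuous as $\epsilon\to0$ and under uniform convergence of $R$. Indeed, only finitely many modes are present. The average in (6) is approximated, uniformly in mean square, by an empirical average over independent configurations. The energies of these configurations form a Gaussian vector with converging covariance. Since second moments are bounded, the means and the distance converge too. Hence (16) and (24) pass to the continuum.

At fixed $K'$, the potential $W$ is a smooth stationary Gaussian field on a finite dimensional space, so it grows sublinearly. Laplace's principle gives $U\to U_{K'}$ as $\tau\to0$. By (16), lowering $\tau$ from $K'^{-\nu}$ to zero costs $O(K'^{-1/12})$ in mean absolute value.

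Let $\mathcal M_K$ be the second model in (24), at $\epsilon=0$ and $K'=\infty$. We have shown that

$$
\limsup_{K'\to\infty}\operatorname{dist}(U_{K'},\mathcal M_K)\lesssim K^{-1/12}.\tag{25}
$$

The centered laws are therefore Cauchy. They have bounded variance, so they converge.

For the mean, take $f$ linear in (18), and recall that $c=0$ on the curve. Replacing the running value of $\Delta_uR(0)$ by its initial value costs $\lesssim\int_K^\infty k^{d-2-\nu}dC_k(0)\lesssim K^{-1/12}$. Thus $\mathbb EU_{K'}-\frac12\Delta_uR(0)C_{K'}(0)$ is Cauchy as well.

For the minimizer, fix a trigonometric polynomial $h$ and put $q=(h,Dh)$. For large $K$ and $s>0$, the trial configurations $\phi_K\pm sh$ give

$$
\frac{U_K(-sh)-U_K(0)}s-\frac{sq}2\le(Dh,\phi_K)\le\frac{U_K(0)-U_K(sh)}s+\frac{sq}2.\tag{26}
$$

By stationarity, this interval has mean length $sq$. Letting $K\to\infty$ and then $s\to0$ proves joint convergence of the Fourier coefficients, and with it Result A.

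We return to the microscopic model (1). Up to a constant, $F/E_0$ has the form (6) with $C=D^{-1}$, but its disorder need not be regular. To make it regular, split

$$
D^{-1}=C'+c_0\epsilon^2,\qquad c_0=1/(10d).
$$

For large $L$ we have $D\le5d/\epsilon^2$, so $C'\ge D^{-1}/2$. The second part describes independent displacements at each site, of variance $\sigma^2=c_0\tau\epsilon^{2-d}$. Integrating them out gives exactly (6), up to a constant, with covariance $C'$ and

$$
W_x=-\tau(\ln Y_x-\mathbb E\ln Y_x),\qquad Y_x(\phi)=1+\int d^Nu\,\Gamma_{a^2\sigma^2}(u-a\phi)\,\xi(u,x),\tag{27}
$$

where $\xi=e^{-V/T}/\mathbb Ee^{-V/T}-1$.

For each $n$ and large $T$, we have $\|\int h\xi\|_{(n)}\lesssim T^{-1}\|h\|_{L^2(\mathbb R^N)}$. For finite range disorder, split $\mathbb R^N$ into finitely many families of independent cubes and use Burkholder's inequality. For Gaussian $V$, use the Gaussian Poincaré inequality, which bounds the $n$-th moment of a centered variable by that of its gradient. Here the squared gradient is

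$$
T^{-2}\iint h(u)h(u')\,[1+\xi(u)][1+\xi(u')]\;\mathbb EV(u)V(u'),
$$

and integrability of the covariance gives the bound.

Jensen's inequality bounds the positive and negative moments of $Y_x$. Moreover $\tau^2T^{-2}a^{-N}=g^{-1}(L/b)^{4-d}\epsilon^d$ by (2). For $d=3$ we have $\sigma\asymp1$, so (7) follows. Also $W_x=-\tau(Y_x-1)+O(\omega^2/\tau)$ in every moment, together with its derivatives. Its covariance is $\epsilon^dR$, with

$$
R=(L/b)^{4-d}\,\Gamma_{2\sigma^2}*\pi_T+O(\omega/\tau),\qquad\pi_T(\phi)=g^{-1}a^NT^2\,\mathbb E\xi(a\phi)\xi(0).\tag{28}
$$

By dominated convergence, $T^2\mathbb E\xi(u)\xi(0)\to\mathbb EV(u)V(0)$ in $L^1$. So $\pi_T$ is bounded in $L^1$ and concentrates to a $\delta$-function. For $d=2$ we have $\sigma^2\asymp1/\ln L$, and these bounds hold up to powers of $\ln L$.

For $d=3$ we also need that the third moments of $W_x$ and its derivatives are $o(\omega^3)$, uniformly in their arguments. For finite range disorder, $|\mathbb E\prod_{i=1}^3\int h_i\xi|\lesssim T^{-3}\prod_i\|h_i\|_{L^3}$, which gains a factor $a^{-N/2}$. For Gaussian $V$, the linear part $-V/T$ of $\xi$ has zero third moments. The Poincaré inequality shows that the remainder gains a factor $1/T$.

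We now replace each $W_x$ in turn by a Gaussian field $W_x^G$ with the same covariance. Expand $f(U)$ in the strength of site $x$, around the cavity value $U^c$. The $n$-th derivative of $U_\alpha$ is $(-\tau)^{1-n}$ times the $n$-th thermal cumulant of $W_x(\phi(x))$. Terms up to second order have the same mean for both fields. For $d=2$, the third order remainders sum to $\epsilon^{1-o(1)}$, and the replacement is complete.

For $d=3$ we have $\tau\asymp\epsilon$, and we expand to fourth order. The remainder is $O(\omega^5/\tau^4)=O(\epsilon^{7/2})$. So are the third and fourth order terms that contain at least two derivatives of $f$. After averaging over site $x$, the other terms are

$$
\sum_\alpha f_\alpha(U^c)\big[\tau^{-2}\langle\Phi_3\rangle_\alpha+\tau^{-3}\langle\Phi_4\rangle_\alpha\big].
$$

Here $\Phi_n$ is a combination of $n$-point moments of the site potential, evaluated on replicas of $\phi(x)$. By stationarity it may be evaluated on $\delta\phi(x)$ instead.

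We have $\|\Phi_3''\|_\infty=o(\omega^3)$ and $\|\Phi_4''\|_\infty\lesssim\omega^4$. The cavity disorder is regular and $K\asymp1/\epsilon$. So (14) replaces the square bracket by a deterministic constant of size $O(\epsilon^{5/2})$, with error $o(\epsilon^3)$. Shifting $U$ absorbs this constant, with error $O(\epsilon^{5/2}\omega)=O(\epsilon^4)$. There are $\epsilon^{-3}$ sites, so the distance to the Gaussian model tends to zero.

It remains to bring this Gaussian model onto the curve $\tau=K^{-\nu}$. First interpolate linearly from $C'$ to $C_{K_0}$, using (18).

- For $d=3$, take $K_0=c/\epsilon$, with $c$ so small that half of the modes have $D\ge2K_0^2$. Then $C_{K_0}(0)\le C'(0)$. The symbol $\dot C$ is $\epsilon^2$ times a uniformly smooth function of $\epsilon p$, so its kernel has $L^1$ norm $O(\epsilon^2)$. By (14), the cost is $O(\epsilon^{1/2})$.
- For $d=2$, take $K_0=\epsilon^{-1/2}$. Then $\|\dot C\|_{\rm op}\lesssim\epsilon$ and the cost is $\epsilon^{1-o(1)}$. This step smooths the potential over a variance tending to $1/2$. Afterwards the derivatives of $R$ are bounded, with no logarithms.

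Next lower the cutoff at fixed $\tau$ to $K'=\tau^{-1/\nu}$, which tends to infinity. By (19), this costs $O(K'^{-1/12})$. The total smoothing variance is now $1-\tau C_{K'}(0)$, which tends to one. By (28), the correlator tends to $\ell^{4-d}\Gamma_2=R_*$.

Finally apply (24) and continuity at fixed $K$. This gives

$$
\limsup\operatorname{dist}(F/E_0,\mathcal M_K)\lesssim K^{-1/12}.
$$

Comparison with (25) proves convergence of the free energies. By (8) and Jensen's inequality, (26) also holds for $U=F/E_0$, with $\langle\phi\rangle$ in place of $\phi_K$. This proves the joint convergence in Result B.

We next consider second moments. For $d=3$, (10) makes the squared centered free energies uniformly integrable. For $d=2$, (10) holds only up to powers of $\ln L$. However, the model is within $\epsilon^{1-o(1)}$ of the Gaussian model at $K_0$, uniformly in the shapes, and (10) holds there without logarithms. Test with squares smoothly truncated at $\epsilon^{-1/4}$. This shows that the second moments of $U-\mathbb EU$ and of $U(h)-U(0)$ agree in the two models up to $O(\epsilon^{1/3})$.

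In both dimensions the variance therefore converges, and the squares are uniformly integrable. By (26) with $s=1$, it follows that $\mathbb E|\langle\phi_p\rangle|^2\to S_p$.

For $h$ supported in $\Lambda$ we also have $\|U(h)-U(0)\|_{(2)}\lesssim|\Lambda|^{2/5}$. For $d=3$ this follows from (10). For $d=2$, the square of this norm is bounded both by $|\Lambda|(\ln L)^{O(1)}$ and by $O(|\Lambda|+\epsilon^{1/3})$, which suffices. Optimizing $s$ in (26) now gives

$$
\mathbb E(Dh,\langle\phi\rangle)^2\lesssim q\,|\Lambda|^{2/5}.
$$

Take for $h$ a tent function of height one and radius $c/k$, in each component in turn. Then $q\lesssim k^{2-d}$, and $|h_p|\gtrsim k^{-d}$ for $|p|\le2k$. Translation invariance gives

$$
\sum_{k\le|p|<2k}\mathbb E|\langle\phi_p\rangle|^2\lesssim k^{d-2-2d/5}\le k^{-1/5}.\tag{29}
$$

This is summable over dyadic $k$. By (9), the thermal part of $B$ is exactly $B_0$. This proves (5), and also that $\mathbb E\langle|\phi(x)|^2\rangle\lesssim1$.

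To show that the limit is nontrivial, we may by universality choose $V$ Gaussian with nonnegative covariance. Let $\pi$ be the probability density proportional to $\mathbb EV(a\phi)V(0)$. The variable

$$
X=E_0^{-1}\sum_x\int d^Nu\,\Gamma_{a^2}(u)V(u,x)
$$

has bounded variance. Gaussian integration by parts gives

$$
\mathbb E\,XU(\psi)=(L/b)^{4-d}\,\mathbb E\Big\langle\int_x(\Gamma_1*\pi)(\psi+\phi)\Big\rangle.
$$

Since $\phi(x)$ has a bounded second moment, this is bounded below at $\psi=0$. Hence $\operatorname{Var}U_\infty(0)>0$.

For $\psi=sh$, with $h=\cos(p\cdot x)$ in one component, the same expression tends to zero as $L\to\infty$ and then $s\to\infty$. So for large fixed $s$, $\|U(sh)-U(0)\|_{(2)}$ stays away from zero. By (8) and stationarity, this norm is at most $s\|(Dh,\langle\phi\rangle)\|_{(2)}$. Thus $S_p>0$, and Result B is proved.

Let us compare with [4]. The correlator (4) is the shape found there from the linearized FRG flow. We have shown that it is the exact disorder of a limiting model, and that this model exists. For $d=3$, the lengths (2) agree with [4], with the lattice constant $G_L$ now explicit.

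Two formulas of [4] need correction. For $d=2$, (2) gives $a^2\simeq(4+N)T\ln T/(8\pi\kappa)$ and $b\propto(T\ln T)^{(4+N)/4}$, instead of pure powers. This is the form suggested by the usual thermal smoothing argument [1,3]. Also, $\operatorname{Var}F/T^2$ does not converge to a function of $L/b$ at fixed microscopic cutoff. By (5) it diverges like $(\ln L)^2$ for $d=2$ and like $L^2$ for $d=3$.

In summary, the high temperature crossover of pinned manifolds in $d=2,3$ is universal for every $N$, and it is governed by the ground state problem (3) with correlator (4). The proof assumes harmonic elasticity, independent disorder at different $x$, and periodic boundary conditions with a confining well. It holds at every finite $\ell$, but does not determine the exponents as $\ell\to\infty$. In particular, the decay of the large scale roughness with temperature predicted in [3,4] is not proved here.

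---

[1] G. Blatter, M. V. Feigel'man, V. B. Geshkenbein, A. I. Larkin and V. M. Vinokur, Rev. Mod. Phys. **66**, 1125 (1994).

[2] A. I. Larkin and Yu. N. Ovchinnikov, J. Low Temp. Phys. **34**, 409 (1979).

[3] T. Nattermann, Y. Shapir and I. Vilfan, Phys. Rev. B **42**, 8577 (1990); M. Müller, D. A. Gorokhov and G. Blatter, Phys. Rev. B **63**, 184305 (2001).

[4] S. Bustingorry, P. Le Doussal and A. Rosso, arXiv:1006.0603.

[5] T. Alberts, K. Khanin and J. Quastel, Ann. Probab. **42**, 1212 (2014).

[6] P. S. Dey and N. Zygouras, arXiv:1503.01054; F. Caravenna, R. Sun and N. Zygouras, J. Eur. Math. Soc. **19**, 1 (2017).

[7] A. Krishnan and J. Quastel, arXiv:1610.06975; J. Ransford, arXiv:2304.04871.

[8] F. Caravenna, R. Sun and N. Zygouras, Invent. Math. **233**, 325 (2023).

[9] B. Dembin, D. Elboim, D. Hadas and R. Peled, arXiv:2401.06768. For long ranged disorder see B. Dembin, D. Elboim and R. Peled, arXiv:2504.10379.

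[10] G. Ben Arous and P. Kivimae, arXiv:2410.19094 and arXiv:2410.22601. See also Y. V. Fyodorov, B. Lacroix-A-Chez-Toine and P. Le Doussal, arXiv:2511.23060.

[11] J. Polchinski, Nucl. Phys. B **231**, 269 (1984).

[12] U. Schulz, J. Villain, E. Brézin and H. Orland, J. Stat. Phys. **51**, 1 (1988).

[13] C. Stein, Proc. Sixth Berkeley Symp. Math. Statist. Probab. **2**, 583 (1972).

[14] S. Chatterjee, Ann. Probab. **34**, 2061 (2006).

[15] D. L. Burkholder, Ann. Probab. **1**, 19 (1973).

[16] L. Gross, Amer. J. Math. **97**, 1061 (1975).
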